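\documentclass[10pt,reqno,a4paper]{article}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\renewcommand{\S}{\mathbb S}
\newcommand{\JJ}{\mathbb J}
\newcommand{\II}{\mathbb I}
\newcommand{\mA}{\mathcal A}
\newcommand{\mD}{\mathcal D}
\newcommand{\mF}{\mathcal F}
\newcommand{\mG}{\mathcal G}
\newcommand{\mH}{\mathcal H}
\newcommand{\mJ}{\mathcal J}
\newcommand{\mK}{\mathcal K}
\newcommand{\mL}{\mathcal L}
\newcommand{\mN}{\mathcal N}
\newcommand{\mO}{\mathcal O}
\newcommand{\mR}{\mathcal R}
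\newcommand{\mU}{\mathcal U}
\newcommand{\mV}{\mathcal V}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fo}{\mathfrak o}
\newcommand{\tp}{\mathtt p}
\newcommand{\tx}{\mathtt x}
\newcommand{\ty}{\mathtt y}
\newcommand{\tz}{\mathtt z}
\newcommand{\tn}{\mathtt n}
\newcommand{\e}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\lm}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\pa}{\partial}
\newcommand{\od}{\omega\cdot\partial_\varphi}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\ad}{ad}

\title{Quasi-periodic oscillations of a liquid drop with capillarity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent
\textbf{Abstract.}
We study a three-dimensional drop of ideal, irrotational fluid held together by surface tension.
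For every $\nu\ge2$ we construct smooth solutions, close to the ball, that are quasi-periodic in time with $\nu$ independent frequencies.
They are axisymmetric nonlinear superpositions of $\nu$ Rayleigh modes.
The degrees of the modes form any sufficiently lacunary subset of a set of even integers of density one, and the amplitudes range over a set of density one at the origin.
Thus the drop has invariant tori of arbitrarily large dimension. No external parameter is used.
The proof combines a reduction of the linearized operator along the meridians, a paradifferential Lyapunov-Schmidt reduction that allows exact resonances, and an asymptotic computation of the frequency-amplitude map.

\tableofcontents

\section{Introduction and main results}

Let an incompressible, inviscid fluid of unit density fill a bounded region $D_t\subset\R^3$ and move with velocity $\nabla\Phi$. If surface tension is the only force, then
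\begin{equation}\label{drop}
\Delta\Phi=0\ \text{ in }D_t,\qquad
V_t=\pa_n\Phi,\quad \pa_t\Phi+\tfrac12|\nabla\Phi|^2+\sigma_0\,\mathrm H_t=c(t)\ \text{ on }\pa D_t,
\end{equation}
where $V_t$ and $\mathrm H_t$ are the normal velocity and the mean curvature of $\pa D_t$, and $c(t)$ is irrelevant.
After rescaling space and time, $\sigma_0=1$ and the volume is $4\pi/3$, so the problem has no parameter.
We write $\pa D_t=\{(1+h(t,x))x:x\in\S^2\}$.

Rayleigh \cite{Ray} found that the equations linearized at the ball have the solutions
\begin{equation}\label{rayleigh}
h=\sum_{i=1}^\nu a_i\cos(\Om_{\ell_i}t)\,e_{\ell_i}(x),\qquad
\Om_j:=\sqrt{j(j-1)(j+2)},\quad e_j(x):=\sqrt{2j+1}\,P_j(x_3),
\end{equation}
where $P_j$ is the Legendre polynomial of degree $j$.
For the nonlinear problem, Baldi, Julin and La Manna \cite{BJL} obtained nontrivial global solutions in the form of rotating waves. These are steady in a rotating frame, and their construction involves no small divisors.
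Here we ask whether the multi-frequency motions \eqref{rayleigh} persist.

Our main result, Theorem \ref{thm:main}, says that they do.
There is a set $\mA$, of density one among the even integers, with the following property.
Let $\nu\ge2$, and let $\ell_1<\dots<\ell_\nu$ be elements of $\mA$, each large enough in terms of the preceding one.
Then, for all $a\in(0,\infty)^\nu$ in a set of Lebesgue density one at the origin, problem \eqref{drop} has a global $C^\infty$ solution with
\begin{equation}\label{qp}
h(t,x)=\sum_{i=1}^\nu a_i\cos(\om_it)\,e_{\ell_i}(x)+\tilde h(\om t,x),\qquad
\tilde h=O(|a|^2),\quad \om_i=\Om_{\ell_i}+O(|a|^2).
\end{equation}
Here $\tilde h\in C^\infty(\T^\nu\times\S^2)$, and $\om\in\R^\nu$ is Diophantine.
The solutions are symmetric about the $x_3$-axis and about the equatorial plane. We make no claim on their stability.

There are three difficulties.
The first is that the equations are quasilinear, and that in the latitude variable they are singular at the poles.
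We therefore work with pseudodifferential operators on $\S^2$, and normalize their symbols only along the meridians.

The second is that exact resonances, such as $\Om_4=3\Om_2$ or $\Om_{16}=2\Om_{10}$, cannot be removed by moving a parameter.
To exclude them for a given degree, one must determine the integer points of an elliptic curve.
We use only that there are finitely many, by Siegel's theorem.
The resonant modes are kept in finite blocks during the KAM reduction, and those in the kernel of the linearized operator enter the bifurcation equation. There, the overtones of each excited mode are detuned by another excited mode. This is why $\nu\ge2$.

The third is that the frequencies must be moved by the amplitudes.
The relevant quantity is the ratio between $\om$ and the high normal frequencies, which depend on the length of the meridian.
For a mode of large degree $\ell$, both have a relative shift of order $a^2\ell^2\log\ell$. We compute the two constants and find that their ratio is $17/12$, so they do not cancel.

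The main steps and results are:
\begin{itemize}
\item Proposition \ref{prop:reg} (constant coefficients up to order zero);
\item Propositions \ref{prop:kam} and \ref{prop:inv} (block reducibility and inversion of the linearized operator);
\item Proposition \ref{prop:LS} (Lyapunov-Schmidt reduction);
\item Theorem \ref{thm:kam} (quasi-periodic solutions for every non-degenerate set of degrees);
\item Proposition \ref{prop:generic} and Theorem \ref{thm:main} (non-degenerate sets of every cardinality $\nu\ge2$).
\end{itemize}

\medskip
\emph{Related literature}.
Local existence for \eqref{drop} is proved in \cite{BG,CS,Shao2}.
The rotating waves of \cite{BJL} are extended to multiple eigenvalues in \cite{BLL}, and sharp estimates for the Dirichlet-Neumann operator are in \cite{BJL2}.
Formal expansions of periodic axisymmetric oscillations go back to \cite{TB}. Shao \cite{Shao1} conjectured that Cantor families of them exist, and pointed out the role of elliptic curves.
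We know of no earlier construction of solutions of \eqref{drop} with several independent frequencies.

Over a flat two-dimensional ocean, gravity-capillary standing waves are obtained in \cite{AB} (periodic) and \cite{BM} (quasi-periodic), for most values of the surface tension; see also \cite{BBHM,BFM}.
Quasi-periodic gravity waves are constructed without parameters in \cite{FG}, and as three-dimensional traveling waves in \cite{FMT}.

The order of the conjugations in Section \ref{sec:reg} follows \cite{AB,BM}. The iteration in Section \ref{sec:kam} is a block version of the usual one, see \cite{BBM,EK}.
The Lyapunov-Schmidt approach to small divisors comes from \cite{CW}.
The idea of replacing the Nash-Moser scheme by a paradifferential fixed point equation is due to H\"ormander \cite{Hor}, and it was brought into KAM theory by Alazard and Shao \cite{AS1,AS2}. The variant in Section \ref{sec:LS} requires no tame estimate on the inverse.

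\section{Notations and preliminary estimates}

The measures on $\S^2$ and $\T^\nu$ have total mass one, $\la\cdot,\cdot\ra$ is the $L^2$ scalar product, and $\av$ denotes an average.
From now on $\nabla,\dv,\Delta$ act on $\S^2$, and $\pi_0$ removes the mean on $\S^2$.
The operator $\Lambda$ is the multiplication by $j$ on spherical harmonics of degree $j$. We set
\[
\lm_j:=j(j+1),\qquad \kappa_j:=(j-1)(j+2),\qquad c_j:=\Om_j/j,\qquad \JJ:=\{2,4,6,\dots\}.
\]

\subsection{The functional equation}

Let $\varrho=1+h$, $J=(\varrho^2+|\nabla\varrho|^2)^{1/2}$, $\eta=(\varrho^3-1)/3$ and $\psi(x)=\Phi(\varrho(x)x)$.
The Dirichlet-Neumann operator $G(h)$ maps $\psi$ to $\pa_n\Phi(\varrho(x)x)$, and $\mG=\mG(\eta):=\varrho JG(h)$ is symmetric.
We use the following results of \cite{BJL}.
\begin{itemize}
\item[(D1)] (Propositions 3.1, 3.2, Lemma 3.4.) Problem \eqref{drop} is the system $\pa_t\eta=\pa_\psi H$, $\pa_t\psi=-\pa_\eta H$, the second equation holding up to a function of time, where
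\[
H(\eta,\psi)=\int_{\S^2}\big(\tfrac12\psi\,\mG\psi+\varrho J-1-2\eta\big).
\]
The $\eta$-gradient of the first term is $\frac12\varrho^{-2}(|\nabla\psi|^2-J^2W^2)$, with $W=J^{-2}(\mG\psi+\nabla\psi\cdot\nabla\varrho)$.
\item[(D2)] (Theorem 4.1.) One has $\mG'(\eta)[\hat\eta]\psi=-\mG(\varrho^{-2}W\hat\eta)+\mV\hat\eta$. Here $\mV$ is a first order differential operator, vanishing for $\psi=0$, whose coefficients are smooth functions of finitely many derivatives of $\eta,\psi,\mG\psi$.
\item[(D3)] (Theorem 5.12.) The map $h\mapsto G(h)$ is analytic near $0$ from $H^4(\S^2)$ to the bounded operators $H^{7/2}\to H^{5/2}$. Hence $\nabla H$ is analytic near $0$ from $H^4\times H^4$ to $L^2\times L^2$.
\end{itemize}

Let $\mH$ be the closed span of $\{e_j:j\in\JJ\}$. The condition $\int\eta=0$ fixes the volume.
For $\tx=(k,j)\in\Z^\nu\times\JJ$ let $\la\tx\ra^2=1+|k|^2+\lm_j$. We denote by $X^s$ the space of the functions
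\[
u=(\eta,\psi)=\sum_{\tx}u_\tx e^{ik\cdot\ph}e_j,\qquad u_\tx\in\C^2,\qquad \|u\|_s^2:=\sum_\tx\la\tx\ra^{2s}|u_\tx|^2<\infty,
\]
and we put $X^\infty=\bigcap_sX^s$. We call $u$ \emph{reversible} if $\eta$ is even and $\psi$ is odd in $\ph$.
A small real $u\in X^\infty$ gives a solution $u(\om t)$ of \eqref{drop} if
\begin{equation}\label{F}
F(\om,u):=\mJ\,\od u+\mN(u)=0,\qquad \mJ(\eta,\psi):=(\psi,-\eta),\quad \mN:=\pi_0\nabla H.
\end{equation}
The map $F$ commutes with complex conjugation and with the reversal $(\eta,\psi)(\ph)\mapsto(\eta,-\psi)(-\ph)$.
We denote $L=\pa_uF$. Note that $\mN'(0)=\diag(\mK_0,\Lambda)$, where $\mK_0=-\Delta-2$ has eigenvalues $\kappa_j$.

\subsection{The linear frequencies}

Let $\II=\JJ\cup(-\JJ)$, $\Om_{-j}=-\Om_j$, $\Om_0=0$, and $\sqrt j:=-\sqrt{|j|}$ for $j<0$. For distinct $j,j'\in\II\cup\{0\}$,
\begin{equation}\label{gap}
|\Om_j-\Om_{j'}|\ge c\max(|j|,|j'|)^{1/2},\qquad |\Om_j-\Om_{j'}|\ge c\,|\sqrt j-\sqrt{j'}|^3 .
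\end{equation}
Two degrees $j,j'\in\JJ$ are \emph{commensurable} if $\Om_j/\Om_{j'}$ is rational.
We fix a set $S=\{\ell_1,\dots,\ell_\nu\}\subset\JJ$ of pairwise incommensurable degrees, $\nu\ge1$, and put $\bar\om=(\Om_{\ell_1},\dots,\Om_{\ell_\nu})$.

\begin{lemma}\label{lem:arith}
$(i)$ Every commensurability class is finite. Frequencies from distinct classes are linearly independent over $\mathbb Q$.

$(ii)$ There are $c,\tau_*>0$ such that, for all $k\in\Z^\nu$ and $j,j'\in\II\cup\{0\}$, the number $\bar\om\cdot k+\Om_j-\Om_{j'}$ is zero or has modulus at least $c\la k\ra^{-\tau_*}$.
\end{lemma}

\begin{proof}
For each integer $q\ge1$, the equation $qy^2=j(j-1)(j+2)$ has finitely many integer solutions, by Siegel's theorem \cite[Chapter IX]{Sil}. Square roots of distinct squarefree integers are linearly independent. This proves $(i)$.
In $(ii)$ we may assume that the number has modulus at most $1$, and that $j=j'=0$ if $j=j'$. Then $|j|,|j'|\le C\la k\ra^2$ by \eqref{gap}.
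The number is an algebraic integer of degree at most $2^{\nu+2}$, with conjugates $O(\la k\ra^3)$. If it is nonzero, its norm has modulus at least $1$.
\end{proof}

\subsection{A class of matrices}

Let $d=2\nu+5$ and fix an integer $r\ge3$. Our operators depend on a parameter $\tp=(\om,u)$ in a ball
\[
\mU=\{(\om,u):u\text{ real},\ |\om-\bar\om|+\|u\|_{s_1}<\delta\}
\]
with center $\bar\tp=(\bar\om,0)$. ``Near $\bar\tp$'' means on $\mU$, for some large integer $s_1$ and some small $\delta$.

\begin{definition}
Let $\sigma\ge0$ and $K\ge2$. A matrix $A(\tp)$ with $2\times2$ entries $A_{\tx\ty}$ has \emph{type} $(\sigma,K,b)$ if
\[
\|A_{\tx\ty}\|_{C^r(\mU)}\le C\la\ty\ra^\sigma\ \text{ for all }\tx,\ty,\qquad
\|A_{\tx\ty}\|_{C^r(\mU)}\le C\la\tx\ra^{-b}\ \text{ for }\la\tx\ra>K\la\ty\ra.
\]
We split $A=A^\flat+A^\sharp$, where $A^\flat$ contains the entries with $\la\tx\ra\le K\la\ty\ra$.
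\end{definition}

In what follows $b$ can be taken arbitrarily large, at the cost of shrinking $\mU$, while $\sigma$ and $K$ never depend on $b$.

\begin{lemma}\label{lem:type}
Let $A,B$ have type $(\sigma,K,b)$, with $b\ge\sigma+d$.

$(i)$ The operators $A^\flat:X^{s+\sigma+d}\to X^s$, for every $s\ge0$, and $A^\sharp:X^0\to X^{b-d}$ are bounded and of class $C^r$ in $\tp$.

$(ii)$ The product $AB$ has type $(2\sigma+d,K^2,b-\sigma-d)$.
\end{lemma}

\begin{proof}
There are $O(N^{\nu+1})$ indices with $\la\tx\ra\le N$. Hence in $(i)$ the series of the weighted entries converges absolutely in $C^r$.
For the first bound in $(ii)$, split $\sum_\ty A_{\tx\ty}B_{\ty\tz}$ at $\la\ty\ra=K\la\tz\ra$.
If $\la\tx\ra>K^2\la\tz\ra$, split it at $\la\ty\ra=\la\tx\ra/K$. Below this threshold the terms are $O(\la\tx\ra^{\sigma-b})$, and above it they are $O(\la\ty\ra^{\sigma-b})$.
\end{proof}

\begin{lemma}\label{lem:N}
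There is $\delta_0>0$ such that $\mN:X^d\to X^0$ is holomorphic in the complex ball $\|u\|_d<\delta_0$. In this ball, for all integers $s,b\ge0$,
\begin{gather}
\|\mN'(u)v\|_s\le C_s\big(\|v\|_{s+d}+\|u\|_{s+d}\|v\|_d\big),\qquad |\mN'(u)_{\tx\ty}|\le C\la\ty\ra^d,\label{tame}\\
|\mN'(u)_{\tx\ty}|\le C_b\la\tx\ra^{-b}\qquad\text{if }\la\tx\ra>2\la\ty\ra\text{ and }\|u\|_{2b+3d}<\delta_0.\label{local}
\end{gather}
In particular, by Cauchy's estimates, $L$ has type $(d,2,b)$ near $\bar\tp$, for every $b$.
\end{lemma}

\begin{proof}
In this proof we consider all functions on $\T^\nu\times\S^2$, without symmetry.
Since $H^d(\T^\nu\times\S^2)$ embeds in $C^0(\T^\nu,H^4)$, by (D3) the map $\mN:H^d\to L^2$ is holomorphic and bounded in a ball of radius $2\delta_0$.
It commutes with the action of $\T^\nu\times SO(3)$. Let $Z$ stand for any of the $\nu+3$ standard generators.
Then $Z^\alpha(\mN'(u)v)$ is a sum of terms
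\[
\mN^{(q+1)}(u)[Z^{\alpha_0}v,Z^{\alpha_1}u,\dots,Z^{\alpha_q}u],\qquad |\alpha_0|+\dots+|\alpha_q|=|\alpha|.
\]
Cauchy's estimates and interpolation give \eqref{tame}. In the same way, $\ad_Z^\alpha\mN'(u):H^d\to L^2$ is bounded in terms of $\|u\|_{d+|\alpha|}$.
The operator $1-\sum Z^2$ commutes with every $Z$ and has eigenvalues $\la\tx\ra^2$. Moreover $[Z^2,A]=\ad_Z^2A+2(\ad_ZA)Z$. Commuting $n$ times, we get
\[
\big|\la\tx\ra^2-\la\ty\ra^2\big|^n|\mN'(u)_{\tx\ty}|\le C_n\la\ty\ra^{n+d}\qquad\text{for }\|u\|_{2n+d}<\delta_0 .
\]
The choice $n=b+d$ gives \eqref{local}.
\end{proof}

\section{Reduction of the linearized operator up to order zero}\label{sec:reg}

In this section we conjugate $L$ to a diagonal operator plus a bounded remainder.
We identify a pair of functions in $\mH$ with a sequence indexed by $\II$, the negative indices corresponding to the second function.
Let $\theta$ be the colatitude. The meridian of the drop has length $\int_0^\pi J\,d\theta$, and we define
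\begin{equation}\label{m}
\mathfrak m(\ph):=\Big(\frac1\pi\int_0^\pi J\,d\theta\Big)^{-3/2},\qquad m=m(u):=\av_\ph\mathfrak m .
\end{equation}

\begin{proposition}\label{prop:reg}
Let $\gamma,\tau>0$. There exist $\sigma,K$ such that, for every $b$, the following holds near $\bar\tp$.
There are matrices $\Phi_1^{\pm1},\Phi_2^{\pm1}$ of type $(\sigma,K,b)$, a real function $m'\in C^r(\mU)$, and a matrix $R(\ph)=\sum_kR(k)e^{ik\cdot\ph}$ indexed by $\II$, such that $m'$ and $R$ vanish for $u=0$, and
\begin{equation}\label{Rdecay}
\|R_{jj'}(k)\|_{C^r(\mU)}\le C\big(1+|k|+\big||j|-|j'|\big|\big)^{-b}.
\end{equation}
If $u\in X^\infty$ and $|\om\cdot k|\ge\gamma\la k\ra^{-\tau}$ for all $k\ne0$, then
\begin{equation}\label{conj}
\Phi_2L\Phi_1=-i\od+D+R,\qquad D:=\diag_{j\in\II}\big(m\Om_j+m'\sqrt j\big).
\end{equation}
\end{proposition}

\subsection{Pseudodifferential operators on axisymmetric functions}

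Let $\Psi^\mu$ be the Fr\'echet space of the pseudodifferential operators on $\S^2$ whose symbols have an expansion in homogeneous terms of degrees $\mu,\mu-\frac12,\mu-1,\dots$, and which commute with $\pi_0$, with the rotations around the $x_3$-axis and with the reflection $x_3\mapsto-x_3$.
We say \emph{classical} when the steps are integers.
Differential operators $A$ are tacitly replaced by $\pi_0A\pi_0$. In this section $\Lambda$ and $\mK_0$ are redefined as the identity on the harmonics of degree $0$ and $1$. These changes are smoothing operators.
We put $\Om=(\Lambda\mK_0)^{1/2}$, which is classical of order $3/2$.

With a partition of unity and averaging, we fix a continuous linear map $\Op$ from invariant homogeneous symbols to classical operators. It sends real symbols to symmetric operators, and real even symbols to real operators.

Let $\Sigma\subset T^*\S^2\setminus0$ be the set of the covectors tangent to meridians. It is the zero set of the symbol $p_\phi$ of $D_\phi=-i(x_1\pa_2-x_2\pa_1)$, and $dp_\phi\neq0$ on $\Sigma$, also over the poles.
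On $\Sigma$, the principal symbol of $A\in\Psi^\mu$ has the form $a(\theta)|\xi|^\mu$. Here $\theta\in\R/2\pi\Z$ is the arclength from the north pole along the great circle oriented by $\xi$, and $a$ is $\pi$-periodic. We call $a$ the \emph{meridian symbol} of $A$.
Extending from $\Sigma$ and averaging, we associate with each smooth $\pi$-periodic $a$ an operator $\Op_\mu(a)$ with this meridian symbol.
We use four facts.

\begin{itemize}
\item[(P1)] Smooth families of pseudodifferential operators are stable under products, adjoints, inversion of invertible elliptic operators, and conjugation by smooth families of diffeomorphisms.
If $\eta$ depends smoothly on parameters, then $\mG(\eta)$ is a smooth family of classical operators with principal symbol $\varrho J|\xi|_g$, where $g$ is the metric of the surface. Indeed the Dirichlet-Neumann operator is obtained, by an inversion and a product, from the single and double layer operators, whose kernels depend smoothly on the parameters. See \cite[Chapter 7]{Tay}.
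\item[(P2)] A symmetric $A\in\Psi^\mu$ with zero meridian symbol coincides on $\mH$ with a symmetric operator of order $\mu-\frac12$, and of order $\mu-1$ if $A$ is classical. Indeed its principal symbol is $a_1p_\phi$, and we subtract $\Op(a_1)D_\phi$, which vanishes on $\mH$.
\item[(P3)] The operator $i[\Om,\Op_\mu(a)]$ has order $\mu+\frac12$ and meridian symbol $\frac32a'(\theta)$, because the geodesic flow acts on $\Sigma$ by translation in $\theta$.
\item[(P4)] Let $B\in\Psi^{1/2}$ be a smooth family of symmetric operators. By the energy estimate, $e^{iB}$ is bounded on every $H^s(\S^2)$. By Duhamel's formula, each derivative in a parameter and each commutator with $\Lambda$ costs half a derivative. These bounds involve finitely many seminorms of $B$ and of its derivatives.
Moreover $e^{-iB}Ae^{iB}$ is a smooth family in $\Psi^\mu$ if $A$ is. To see this, use Taylor's formula for $e^{-itB}Ae^{itB}$: since $\ad_B^nA\in\Psi^{\mu-n/2}$, the remainder and any given number of its derivatives are as smoothing as we wish.
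\end{itemize}

We also fix $\chi\in C^\infty(\C,\R)$, radial, with $\chi(z)=0$ for $|z|\le\frac12$ and $\chi(z)=1$ for $|z|\ge1$. By $(\od)^{-1}$ we mean the multiplier $\chi(\gamma^{-1}\la k\ra^\tau\om\cdot k)/(i\om\cdot k)$, which is defined and smooth for all $\om$.

\subsection{Proof of Proposition \ref{prop:reg}}

Let $u$ be real, smooth and small. We compute as if $\om$ were Diophantine. The resulting formulas define all the objects for every $\om$. Each remainder below vanishes for $u=0$.

\emph{Step 1: the good unknown.}
Let $f=\varrho^{-2}W$. By (D1), (D2), the Hessian of $H$ is the quadratic form
\[
\la\mG(\hat\psi-f\hat\eta),\hat\psi-f\hat\eta\ra+2\la\mV\hat\eta,\hat\psi\ra+\la\mK_1\hat\eta,\hat\eta\ra,
\]
where $\mK_1$ is a second order differential operator whose principal part comes from the area $\int\varrho J$.
With the symplectic map $\mathcal T(\hat\eta,\hat\psi)=(\hat\eta,\hat\psi+f\hat\eta)$ we get
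\begin{equation}\label{step1}
\mathcal T^TL\mathcal T=\mJ\,\od+\begin{pmatrix}\mK&V\cdot\nabla\\-V\cdot\nabla&\mG\end{pmatrix}+\Psi^0 .
\end{equation}
Here $V$ is a real invariant vector field, and $\mK$ is real, symmetric, classical and elliptic of order $2$.
On $\Sigma$ one has $|\xi|_g=|\xi|/J$. The meridian symbols of $\mG$ and $\mK$ are $\varrho$ and $\varrho^{-1}J^{-3}$.

Let $M(\ph)$ be real and invertible. Multiplying \eqref{step1} by $\diag(M^{-T},M)$ on the right and by its transpose on the left replaces
\begin{equation}\label{rule}
\mG,\quad\mK,\quad V\cdot\nabla\qquad\text{by}\qquad M^T\mG M,\quad M^{-1}\mK M^{-T},\quad M^{-1}(V\cdot\nabla)M+M^{-1}(\od M).
\end{equation}
In the next two steps the last operator is again a vector field plus an element of $\Psi^0$, so the form \eqref{step1} is preserved.

\emph{Step 2: arclength.}
Let $\tilde\theta(\theta)=\pi\int_0^\theta J/\int_0^\pi J$. The function $\tilde\theta-\theta$ is smooth, odd and $\pi$-periodic, so it defines a smooth equivariant diffeomorphism of $\S^2$.
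Take for $M$ the composition with this diffeomorphism, followed by $\pi_0$. It is invertible on functions of zero mean, because compositions preserve constants.
After this step, the product of the meridian symbols of $\mG$ and $\mK$ is $J^{-3}(d\tilde\theta/d\theta)^3=\mathfrak m(\ph)^2$.

\emph{Step 3: symmetrization.}
Let $p_\mG,p_\mK>0$ be the principal symbols of $\mG,\mK$, and let $\mu=(p_\mK/p_\mG)^{1/4}$. Put $M'=(\mK_0/\Lambda)^{1/4}+\Op(\mu-|\xi|^{1/4})$.
The operator $M'\mG M'-M'^{-1}\mK M'^{-1}$ is real, symmetric and classical of order $\frac12$. Let $p$ be its principal symbol, and use \eqref{rule} with
\[
M=M'-\Op\big(\tfrac14p\,\mu\,(p_\mG p_\mK)^{-1/2}\big).
\]
Now the two diagonal entries differ by an operator of order $-\frac12$. By (P2) they equal $\mathfrak m\Om$ on $\mH$, up to symmetric operators of order $\frac12$.
In the coordinates $\hat\eta\pm i\hat\psi$, after multiplication by a constant matrix on the left, the operator is
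\begin{equation}\label{step3}
-i\od+\diag(A,-\bar A)+R,\qquad R\in\Psi^0,
\end{equation}
where $A=\mathfrak m\Om+A_1$ and $A_1\in\Psi^1$ is symmetric. The meridian symbol of $A_1$ is that of $-iV\cdot\nabla$, so it is odd in $\theta$.

\emph{Step 4: reparametrization of time.}
Let $\alpha=(\od)^{-1}(\mathfrak m/m-1)$ and $\mathcal Pf(\ph)=f(\ph+\om\alpha(\ph))$. Then $\od\circ\mathcal P=(\mathfrak m/m)\,\mathcal P\circ\od$.
We multiply \eqref{step3} by $\mathcal P^{-1}(m/\mathfrak m)$ on the left and by $\mathcal P$ on the right. The result has the same form, with $m$ in place of $\mathfrak m$.

\emph{Step 5: decoupling.}
Suppose that the off-diagonal entries $R_{12},R_{21}$ have order $\mu\le0$. Conjugate by $I+X$, where $X$ is off-diagonal, $X_{12}=-(2m\Om)^{-1}R_{12}$ and $X_{21}=(2m\Om)^{-1}R_{21}$.
The form \eqref{step3} and the operator $A$ are preserved. Since $A-m\Om\in\Psi^1$, the new off-diagonal entries have order $\mu-\frac12$.
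We repeat this until their order is $-b-r$. The product of these conjugating operators is a single family in $\Psi^0$.

\emph{Step 6: orders $1$ and $\frac12$.}
Let $B\in\Psi^{1/2}$ be symmetric. Conjugation by $\diag(e^{iB},e^{-i\bar B})$ replaces $A$ by the symmetric operator
\[
e^{-iB}Ae^{iB}+\int_0^1e^{-itB}(\od B)e^{itB}\,dt .
\]
We use this three times.
The meridian symbol $a_1$ of $A_1$ has zero mean in $\theta$. Take $B=\Op_{1/2}(\beta_1)$ with $\frac32m\,\pa_\theta\beta_1=-a_1$. By (P2)--(P4), $A$ becomes $m\Om+A_2$, with $A_2\in\Psi^{1/2}$ symmetric.
Let $a_2$ be its meridian symbol, and $a_3(\ph)=\av_\theta a_2$. Take $B=\Op_0(\beta_2)$ with $\frac32m\,\pa_\theta\beta_2=a_3-a_2$. Then $A$ becomes $m\Om+a_3\Lambda^{1/2}$, up to a term of order zero, which we put into $R$. Both $\beta_1$ and $\beta_2$ are chosen with zero mean in $\theta$.
Finally let $m'=\av_\ph a_3$ and $B=[(\od)^{-1}(m'-a_3)]\Lambda^{1/2}$.

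This gives \eqref{conj}. The diagonal entries of $R$ are in $\Psi^0$. The off-diagonal ones are operators of order $-b-r$, multiplied on both sides by flows as in (P4).

\emph{Step 7: the estimates.}
Let $\tp$ move along a smooth curve in a small neighborhood of $\bar\tp$ in the Fr\'echet space $\R^\nu\times X^\infty$. By (P1)--(P4), all the functions and pseudodifferential operators above depend smoothly on $\ph$ and on the parameter of the curve.
A map $f$ between Fr\'echet spaces that sends smooth curves to smooth curves has jointly continuous derivatives of all orders \cite[3.18, 4.11]{KM}.
By their continuity at $(\bar\tp,0,\dots,0)$ and their multilinearity, for each continuous seminorm $q$ there are $s_1,\delta,C$ such that
\[
q\big(D^nf(\tp)[\hat\tp_1,\dots,\hat\tp_n]\big)\le C\prod_i\|\hat\tp_i\|_{\R^\nu\times X^{s_1}},\qquad 0\le n\le r+1,
\]
for all smooth $\tp\in\mU$. Thus we control any finite number of seminorms near $\bar\tp$, and by density all matrix entries extend to $C^r$ functions on $\mU$.

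Differentiation in $\ph$ and commutation with $\Lambda$ multiply the entry $(\tx,\ty)$ of a $\ph$-dependent operator by the components of $\tx-\ty$. Applied to $R$, this gives \eqref{Rdecay}.
For a factor $A$ of $\Phi_i^{\pm1}$ that is a pseudodifferential operator or a flow, it gives
$|\tx-\ty|^n\|A_{\tx\ty}\|_{C^r}\le C\la\ty\ra^{1+(r+n)/2}$.
Taking $n=0$ and $n=2(b+r)$, we see that $A$ has type $(r,4,b)$.

The remaining factors come from Steps 2 and 4. They are compositions with diffeomorphisms of the torus $\{(\ph,\theta)\}$, close to the identity in $C^1$, times smooth functions.
Let $\ty=(k',j')$. The function $e_{j'}$ is a trigonometric polynomial of degree $j'$ in $\theta$, with nonnegative coefficients of sum $\sqrt{2j'+1}$.
Apply such a factor, or one of its $\tp$-derivatives of order at most $r$, to $e^{ik'\cdot\ph}e_{j'}$. The result is $O(\la\ty\ra^{r+1})$. By non-stationary phase, its Fourier coefficient at $\zeta\in\Z^{\nu+1}$ is $O(\la\ty\ra^{r+1}|\zeta|^{-n})$ for $|\zeta|\ge2|\ty|$, for any given $n$.
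Since $\cos p\theta$ is orthogonal to $e_j$ on $\S^2$ for $|p|<j$, the entry in the row $(k,j)$ involves only $\zeta=(k,p)$ with $|p|\ge j$. Hence these factors have type $(r+1,4,b)$.

The number of factors does not depend on $b$, so Lemma \ref{lem:type}$(ii)$ completes the proof. \qed

\section{Reducibility and inversion}\label{sec:kam}

In this section we remove $R$ from \eqref{conj} and invert the linearized operator.

\subsection{Clusters and small divisors}

We partition $\II$ into \emph{clusters}, putting $j,j'$ together if $\Om_j-\Om_{j'}\in\bar\om\cdot\Z^\nu$.
By Lemma \ref{lem:arith}$(i)$, if $|j|$ is not commensurable with an element of $S$, then $j$ is alone in its cluster. So all clusters are finite, and only finitely many are not singletons. Let $n_0$ be the square of the largest cardinality.

For each cluster $\fa$ choose $\mu_\fa\in\R$ and vectors $k_j\in\Z^\nu$ such that $\Om_j=\mu_\fa+\bar\om\cdot k_j$ for $j\in\fa$.
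We take $\mu_{\fa_0}=0$ for the cluster $\fa_0$ that contains $\pm S$, and $k_j=0$ for singletons.
We also add a dummy singleton $\fo$, with $\mu_\fo=0$.

Let $\diag(D_\fa)$ be a block diagonal matrix, and set $D_\fo=0$. Its \emph{divisors} are the linear maps
\[
\Delta(k,\fa,\fb):X\mapsto\tn^{-1}\big((\om\cdot k)X+D_\fa X-XD_\fb\big),\qquad \tn:=\la k\ra+|\mu_\fa-\mu_\fb|,
\]
on $\fa\times\fb$ matrices. We omit the triples with $k=0$ and $\mu_\fa=\mu_\fb$. For all the others, $\bar\om\cdot k+\mu_\fa-\mu_\fb\ne0$.
By Lemma \ref{lem:arith}$(ii)$ there are $\gamma,C_1>0$ and an integer $\tau_0$ such that, for $\om=\bar\om$ and $D_\fa=\mu_\fa I$,
\begin{equation}\label{base}
|\det\Delta|\ge4\gamma\la k\ra^{-\tau_0}\ \text{ always},\qquad |\det\Delta|\ge4\gamma\ \text{ if }|\mu_\fa-\mu_\fb|\ge C_1\la k\ra .
\end{equation}
We now fix
\begin{equation}\label{constants}
r_0:=4\tau_0+n_0+3,\qquad r:=r_0+5,\qquad \tau:=\tau_0+(\nu+6)r_0,\qquad \tau_1:=(r+1)\tau .
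\end{equation}
The regularized inverse of a divisor is $\Delta^+:=\chi(\gamma^{-1}\la k\ra^\tau\det\Delta)\,\Delta^{-1}$. By Cramer's rule, $\Delta^+=O(\la k\ra^{\tau_1})$ in $C^r$ whenever $\Delta$ is bounded in $C^r$.

\subsection{Block diagonalization}

\begin{proposition}\label{prop:kam}
For every $b$, near $\bar\tp$ there are matrices $U^{\pm1}$ of type $(0,4,b)$ and a block diagonal matrix $D_\infty$, independent of $\ph$, with the following properties.
The blocks of $D_\infty(\bar\tp)$ are $\mu_\fa I$, and the divisors of $D_\infty$ satisfy, uniformly,
\begin{equation}\label{divisor}
\tn\,\Delta(k,\fa,\fb)=\om\cdot k+m(\mu_\fa-\mu_\fb)+O(\tn^{1/3})\quad\text{in }C^r(\mU).
\end{equation}
Call $\tp$ \emph{good} if all of them satisfy
\begin{equation}\label{good}
|\det\Delta(k,\fa,\fb)|\ge2\gamma\la k\ra^{-\tau}.
\end{equation}
For good $\tp$ one has $(-i\od+D+R)U=U\mD_\infty$, where $\mD_\infty:=-i\od+D_\infty$.
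\end{proposition}

\begin{proof}
Let $\beta=4(b+\tau_1+1)$, and apply Proposition \ref{prop:reg} with $\beta+d$ in place of $b$.
We first conjugate by $\diag(e^{-ik_j\cdot\ph})$. This gives $-i\od+D_0+R_0$, where $D_0=D-\diag(\om\cdot k_j)$. Only finitely many $k_j$ are nonzero, so \eqref{Rdecay} holds for $R_0$. By \eqref{gap}, the divisors of $D_0$ satisfy \eqref{divisor}.

For functions on $\mU$ let $\|f\|=\sum_{i\le r}\delta^i\sup\|D^if\|/i!$, and define
\[
|A|_s:=\sum_{k\in\Z^\nu,\,p\in\Z}(1+|k|+|p|)^s\sup_{|j|-|j'|=p}\|A_{jj'}(k)\| .
\]
Then $|AB|_s\le C_s(|A|_s|B|_0+|A|_0|B|_s)$. Since $R_0(\bar\tp)=0$, we have $|R_0|_\beta\le C\delta$. In this proof the constants do not depend on $\delta$.

Given $D_n$ and $R_n$, let $[R_n]$ be the block diagonal part of $R_n(0)$. Let $R_n^>$ contain the harmonics of $R_n$ with $\la k\ra>N_n:=N_0^{(3/2)^n}$. Define
\[
X_n(k)_{\fa\fb}=-\tn^{-1}\Delta_n^+(k,\fa,\fb)\,R_n(k)_{\fa\fb}\qquad\text{for }\la k\ra\le N_n,\ (k,\fa)\ne(0,\fb),
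\]
where $\Delta_n$ are the divisors of $D_n$. The other blocks of $X_n$ are zero. Then put
\[
D_{n+1}=D_n+[R_n],\qquad R_{n+1}=(I+X_n)^{-1}\big(R_n^>+R_nX_n-X_n[R_n]\big).
\]
As long as $|D_n-D_0|_0\le1$ and $N_n^{\tau_1}|R_n|_0$ is small, we have $|X_n|_s\le CN_n^{\tau_1}|R_n|_s$ for $s\le\beta$, and
\[
|R_{n+1}|_0\le C\big(N_n^{-\beta}|R_n|_\beta+N_n^{\tau_1}|R_n|_0^2\big),\qquad |R_{n+1}|_\beta\le C|R_n|_\beta .
\]
Fix $N_0$ large, and then $\delta$ so small that $\e:=N_0^{\beta/2}|R_0|_\beta$ is small. Since $\beta/4\ge\tau_1+1$, induction gives
\[
|R_n|_0\le\e N_n^{-\beta/2},\qquad |R_n|_\beta\le\e C^n .
\]
By interpolation, $\sum_n|X_n|_{\beta/4}\le C\e$. Hence the product $(I+X_0)(I+X_1)\cdots$ and its inverse converge in $|\cdot|_b$, which implies type $(0,4,b)$. Together with the first conjugation, this product defines $U$.
Also $D_n\to D_\infty$ with $|D_\infty-D_n|_0\le C\e N_n^{-\beta/2}$, so \eqref{divisor} holds. All $R_n$ and $X_n$ vanish at $\bar\tp$.

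Let $\tp$ be good. For $\la k\ra\le N_n$ we have
\[
|\det\Delta_n|\ge2\gamma\la k\ra^{-\tau}-C\e N_n^{-\beta/2}\ge\gamma\la k\ra^{-\tau}.
\]
So $\Delta_n^+=\Delta_n^{-1}$, and $I+X_n$ conjugates $-i\od+D_n+R_n$ to $-i\od+D_{n+1}+R_{n+1}$. We pass to the limit entry by entry.
\end{proof}

By \eqref{base}, $\bar\tp$ is good. The conditions \eqref{good} with $\fa=\fb=\fo$ imply the Diophantine condition of Proposition \ref{prop:reg}.

\subsection{The inverse}

The operator $\bar L:=L(\bar\tp)$ is symmetric and diagonal in $\tx$. Its kernel is finite dimensional, and it corresponds to the indices with $\bar\om\cdot k=\pm\Om_j$.
Let $\Pi$ be the orthogonal projector on this kernel, and define
\[
\mF(\om,u):=(I-\Pi)F(\om,u)+\Pi u,\qquad \mL:=\pa_u\mF=L+\Pi(I-L).
\]

\begin{proposition}\label{prop:inv}
There exist $\sigma,K$ such that, for every large $b$, near $\bar\tp$ there is a matrix $E$ of type $(\sigma,K,b)$ with the following property. If $\tp=(\om,u)$ is good and $u\in X^\infty$, then $E\mL=\mL E=I$ on $X^\infty$.
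\end{proposition}

\begin{proof}
We absorb $U$ and $U^{-1}$ into $\Phi_1$ and $\Phi_2$, so that $\Phi_2L\Phi_1=\mD_\infty$ at these parameters.
Let $\Pi_*$ be the projector on the coordinates $k=0$, $j\in\fa_0$. Let $\mD^+$ be the identity on these coordinates, and $\tn^{-1}\Delta^+(k,\fa,\fo)$ on every other block $(k,\fa)$. Define
\[
E_0:=\Phi_1\mD^+\Phi_2,\qquad Y:=\Pi(I-L)+\Phi_2^{-1}(\mD_\infty-I)\Pi_*\Phi_1^{-1}.
\]
At the parameters in the statement, $E_0$ is the inverse of $\mL-Y$.

The projectors $\Pi$ and $\Pi_*$ involve finitely many indices. By Lemma \ref{lem:type}, $E_0Y$ is therefore a $C^r$ family of finite rank operators $X^{\sigma'}\to X^{b-\sigma'}$, for some $\sigma'$ independent of $b$.
At $\bar\tp$, the operator $I+E_0Y=E_0(\bar L+\Pi)$ is injective, hence invertible on $X^{\sigma'}$. So it is invertible near $\bar\tp$.
Its inverse is $I-E_0Y(I+E_0Y)^{-1}$, and the entries of the second term are $O(\la\tx\ra^{\sigma'-b}\la\ty\ra^{\sigma'})$ in $C^r$. Thus the inverse has type $(\sigma',2,b-2\sigma')$.
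We take $E=(I+E_0Y)^{-1}E_0$ and use Lemma \ref{lem:type}$(ii)$, starting from a larger $b$.
\end{proof}

\section{The Lyapunov-Schmidt reduction}\label{sec:LS}

In this section we solve $\mF(\om,u)=w$, for $w$ in the space $V$ of the real reversible elements of $\ker\bar L$.
We fix integers $\sigma,K$ such that both $E$ and $\mL$ have type $(\sigma,K,b)$, and then we fix $b=2\sigma+3d$. This also fixes the set of good parameters.

\subsection{A paradifferential fixed point equation}

\begin{lemma}\label{lem:para}
Let $\sigma'=\sigma+d+1$ and $\mR(u):=\mN(u)-\mN'(u)^\flat u$. There is $s_2$ such that, for every integer $s\ge s_2$, the map $\mR$ is holomorphic from $\{u\in X^s:\|u\|_{s_2}<\delta_0/2\}$ to $X^{s+\sigma'}$. Moreover $\mR(0)=0$ and $\mR'(0)=0$.
\end{lemma}

\begin{proof}
Let $b'=2\sigma'+4d$, $s_2=2b'+3d$ and $t=s+\sigma'$. Let $u_n$ be the truncation of $u$ to $\la\tx\ra\le N:=2^n$, so that $u_0=0$. Put $v_n=u_n-u_{n-1}$ and $M_n=\int_0^1\mN'(u_{n-1}+\lm v_n)\,d\lm$. Then
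\[
\mR(u)=\sum_{n\ge1}\big[(M_n-\mN'(u))^\flat v_n+M_n^\sharp v_n\big],\qquad \|v_n\|_0\le CN^{-s}\|u\|_s .
\]
We have $\|u-u_{n-1}\|_d\le CN^{d-s_2}$. By \eqref{tame} and Cauchy's estimate, the entries of $M_n-\mN'(u)$ are $O(N^{d-s_2}\la\ty\ra^d)$. Only $O(N^d)$ of them are used, so
\[
\|(M_n-\mN'(u))^\flat v_n\|_t\le CN^{t+3d-s_2}\|v_n\|_0\le CN^{-1}\|u\|_s .
\]
By \eqref{local}, $\|M_n^\sharp v_n\|_0\le CN^{d-b'}\|v_n\|_0$.
Writing $M_n^\sharp=M_n-M_n^\flat$, and using \eqref{tame} with $\|u_n\|_{2t+d}\le N^{2t}\|u\|_d$, we also get $\|M_n^\sharp v_n\|_{2t}\le CN^{2t+2d}\|v_n\|_0$. By interpolation,
\[
\|M_n^\sharp v_n\|_t\le CN^{t+(3d-b')/2}\|v_n\|_0\le CN^{-1}\|u\|_s .
\]
So the series converges locally uniformly in $X^t$, and its terms are holomorphic. Finally $\mR'(0)=\mN'(0)^\sharp=0$.
\end{proof}

\begin{proposition}\label{prop:LS}
For every large $s_1$ there is a $C^r$ map $u(\om,w)$, from a neighborhood of $(\bar\om,0)$ in $\R^\nu\times V$ to $X^{s_1}$, whose values are real, reversible and in $X^\infty$. It satisfies $u(\om,0)=0$ and $\pa_wu(\bar\om,0)=I$.
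If $(\om,u(\om,w))$ is good, then
\begin{equation}\label{range}
\Pi u(\om,w)=w,\qquad (I-\Pi)F(\om,u(\om,w))=0 .
\end{equation}
\end{proposition}

\begin{proof}
Let $\mathcal E$ be the matrix obtained from $E^\sharp\mL+E^\flat\mL^\sharp$ by deleting the entries with $\la\tx\ra>K^2\la\ty\ra$.
As in Lemma \ref{lem:type}, $\|\mathcal E_{\tx\ty}\|_{C^r}\le C\la\tx\ra^{\sigma+d-b}\la\ty\ra^\sigma$. For $s\ge b$, the restriction on the support gives
\[
\la\tx\ra^{s+1}\|\mathcal E_{\tx\ty}\|_{C^r}\la\ty\ra^{-s}\le C_s\la\ty\ra^{2\sigma+d+1-b}\le C_s\la\ty\ra^{-d}.
\]
Hence $\mathcal E:X^s\to X^{s+1}$ is bounded and of class $C^r$ in $\tp$, for every $s\ge b$.

Let $\mathsf P$ be the projector on real reversible functions. Take $s_1\ge\max(b,s_2)$, and consider the equation
\begin{equation}\label{fixed}
u=\mathsf P\big[E^\flat\big(w-(I-\Pi)\mR(u)\big)+\mathcal Eu\big],
\end{equation}
where $E$ and $\mathcal E$ are evaluated at $(\om,u)$. By Lemmas \ref{lem:type} and \ref{lem:para}, the right-hand side is a $C^r$ map of $(\om,w,u)$ into $X^{s_1}$.
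At $\bar\tp$ the matrices $\mL$ and $E=\mL^{-1}$ are diagonal in $\tx$, so $E^\sharp=\mL^\sharp=\mathcal E=0$ and $Ew=w$.
Thus the right-hand side and its $u$-derivative vanish at $(\bar\om,0,0)$, and the implicit function theorem gives $u(\om,w)$, with $u(\om,0)=0$ and $\pa_wu(\bar\om,0)=I$.
If a solution belongs to $X^s$, with $s\ge s_1$, then the right-hand side belongs to $X^{s+1}$. Therefore $u(\om,w)\in X^\infty$.

Now let $(\om,u)$ be good. Then $E^\sharp\mL+E^\flat\mL^\sharp=I-E^\flat\mL^\flat$, which has no entries with $\la\tx\ra>K^2\la\ty\ra$. So $\mathcal E=I-E^\flat\mL^\flat$.
Since $\Pi$ and $\mJ\od$ are diagonal in $\tx$, we have $\mF(\om,u)=\mL^\flat u+(I-\Pi)\mR(u)$. Hence \eqref{fixed} becomes
\[
\mathsf PE^\flat f=0,\qquad f:=w-\mF(\om,u)\in X^\infty .
\]
The operator $\mL$ commutes with complex conjugation and with the reversal. So do its inverse $E$ and the truncation $E^\flat$. Since $f$ is real and reversible, $E^\flat f=0$.
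Then $f=\mL Ef=\mL E^\sharp f$. The operator $\mL E^\sharp:X^0\to X^0$ is continuous in $\tp$ and vanishes at $\bar\tp$. In a smaller neighborhood we conclude that $f=0$, which is \eqref{range}.
\end{proof}

\subsection{Measure estimates}

We use two elementary inequalities. Let $f\in C^q(I)$ be real, $q\ge1$, and suppose that $\{|f|\le\alpha\}$ has measure $e>0$. This set contains $q+1$ points at mutual distance at least $e/(2q)$. Lagrange interpolation at $q+1$, respectively $q$, of these points gives
\begin{equation}\label{lagrange}
\inf_I|f^{(q)}|\le C_q\,\alpha\,e^{-q},\qquad \sup_I|f|\le C_q\,\alpha\,(|I|/e)^{q-1}+|I|^q\sup_I|f^{(q)}| .
\end{equation}

\begin{lemma}\label{lem:meas}
Let $\mO$ be a closed cube in a Euclidean space, and let $(\e,\xi)\mapsto\tp=(\om,u)\in\mU$ be of class $C^{r_0}$ on $[0,\e_0]\times\mO$. Assume that
\begin{equation}\label{transv}
\tp(0,\xi)=\bar\tp,\qquad \om/m(u)=\bar\om+\e^2\Theta\xi+O(\e^3),
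\end{equation}
where $\Theta$ is a linear map onto $\R^\nu$. Then the set of the $(\e,\xi)\in[\rho/2,\rho]\times\mO$ for which $\tp$ is not good has measure $o(\rho)$ as $\rho\to0$.
\end{lemma}

\begin{proof}
By \eqref{divisor}, the functions $\det\Delta$ are uniformly bounded in $C^{r_0}$.
By \eqref{base}, the conditions \eqref{good} with $|\mu_\fa-\mu_\fb|\ge C_1\la k\ra$ hold for all small $\e$. For each fixed $k$, so do all the others.
The triples in which $\fa=\fb$ is a singleton all give the same condition. Hence, by \eqref{gap}, there remain $O(\la k\ra^4)$ conditions for each $k$.
We claim that each of them fails on a set of measure at most $C\rho\la k\ra^{-\nu-5}$. The lemma then follows by dominated convergence in $k$.

\emph{Case $|k|\le\rho^{-4}$.}
Fix $\xi$, and let $f(\e)=\mathrm{Re}\det\Delta$ on $[0,\rho]$. Then $|f(0)|\ge4\gamma\la k\ra^{-\tau_0}\ge c\rho^{4\tau_0}$, which is much larger than $\rho^{r_0}\sup|f^{(r_0)}|$.
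The second inequality in \eqref{lagrange}, with $q=r_0$, shows that \eqref{good} fails on a set of $\e$ of measure at most $C\rho\la k\ra^{(\tau_0-\tau)/(r_0-1)}$. This is enough, by \eqref{constants}.

\emph{Case $|k|>\rho^{-4}$.}
Fix $\e\in[\rho/2,\rho]$, and let $n\le n_0$ be the size of the matrix $\Delta$. By \eqref{divisor} and \eqref{transv},
\[
\tilde\Delta:=\frac{\tn}{m|k|\e^2}\,\Delta=\Big(\frac k{|k|}\cdot\Theta\xi+c_*\Big)I+O\big(\e+\e^{-2}|k|^{-2/3}\big)\quad\text{in }C^n(\mO),
\]
where $c_*\in\R$ does not depend on $\xi$. The error is $O(\rho^{2/3})$.
If \eqref{good} fails, then $|\det\tilde\Delta|\le C\la k\ra^{n-\tau}$. This is impossible unless $|c_*|\le C$.
In that case, the $n$-th derivative of $\mathrm{Re}\det\tilde\Delta$ in the direction $\Theta^Tk/|\Theta^Tk|$ is bounded below.
The first inequality in \eqref{lagrange} and Fubini's theorem bound the measure of these $\xi$ by $C\la k\ra^{1-\tau/n}\le C\la k\ra^{-\nu-5}$.
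\end{proof}

\begin{lemma}\label{lem:taylor}
The identities \eqref{range} hold for the Taylor polynomials of order $r$ at $(\bar\om,0)$.
\end{lemma}

\begin{proof}
Suppose that $\mF(\om,u(\om,w))-w$, as a $C^r$ map into $X^0$, has a nonzero Taylor polynomial. Choose a cube $\mO\subset\R^\nu\times V$ on which its lowest homogeneous part does not vanish, and put $(\om,w)=(\bar\om+\e^2\xi',\e^2\xi'')$, with $(\xi',\xi'')\in\mO$.
By Proposition \ref{prop:LS}, none of these parameters is good for small $\e>0$.
On the other hand, $w$ has zero mean in $\ph$, so $m=1+O(\e^4)$. Thus \eqref{transv} holds with $\Theta\xi=\xi'$, contradicting Lemma \ref{lem:meas}.
\end{proof}

\section{Quasi-periodic solutions}

In this section we solve the finite dimensional equation $\Pi F=0$.

\subsection{The bifurcation equation}

We say that $j\in\JJ$ is an \emph{overtone of $\ell$ of order $q$} if $\Om_j=q\Om_\ell$ for an integer $q\ge2$. Let $T_i$ be the finite set of the overtones of $\ell_i$.
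By Lemma \ref{lem:arith}$(i)$, a basis of $V$ is
\[
w_j:=\big(\cos\vartheta_j\;e_j,\ -c_j\sin\vartheta_j\;e_j\big),\qquad j\in S\cup T_1\cup\dots\cup T_\nu .
\]
Here $\vartheta_j=k_j\cdot\ph$, which equals $(\Om_j/\Om_{\ell_i})\,\ph_i$ for $j\in\{\ell_i\}\cup T_i$. We write $w=\sum a_jw_j$ and $\om_i=\Om_{\ell_i}(1+\varsigma_i)$, and define the $C^r$ functions
\[
g_j(\varsigma,a):=\la F(\om,u(\om,w)),w_j\ra .
\]
If all $g_j$ vanish and the parameter is good, then $F=0$ by \eqref{range}.

Let $H_3,H_4$ be the cubic and quartic parts of $H$; their gradients are always projected by $\pi_0$. Let $\bar L^{-1}$ be the inverse of $\bar L$ on $\ker\Pi$, extended by zero on $\ker\bar L$.
We give weight $1$ to $a$ and weight $2$ to $\varsigma$. By Lemma \ref{lem:taylor}, the Taylor coefficients of $u$ are computed recursively from \eqref{range}. This gives, for $j\in\{\ell_i\}\cup T_i$,
\begin{align}
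u&=w-\bar L^{-1}\nabla H_3(w)+(\text{weight}\ge3),\label{uexp}\\
g_j&=-\kappa_j\varsigma_ia_j+\pa_{a_j}Q_3(w)+\pa_{a_j}Q_4(w)+(\text{weight}\ge4),\label{gexp}
\end{align}
where
\[
Q_3(w):=\av_\ph H_3(w),\qquad Q_4(w):=\av_\ph H_4(w)-\tfrac12\la\nabla H_3(w),\bar L^{-1}\nabla H_3(w)\ra .
\]
Since $\mN$ acts pointwise in $\ph$, the same recursion shows that a monomial $\varsigma^\alpha a_{j_1}\cdots a_{j_n}$ occurs in $g_j$ only if
\begin{equation}\label{selection}
k_j=\pm k_{j_1}\pm\dots\pm k_{j_n}\quad\text{for some choice of signs.}
\end{equation}

Let $v_\ell:=-\bar L^{-1}\av_\ph\nabla H_3(w_\ell)$. For incommensurable $\ell,j$, the coefficient of $a_\ell^2a_j^2$ in $Q_4$ is $\frac12A(\ell,j)$, where
\begin{equation}\label{A}
A(\ell,j):=\big\la\big(H_4''(w_\ell)+H_3''(v_\ell)\big)w_j,w_j\big\ra-\big\la\bar L^{-1}H_3''(w_\ell)w_j,H_3''(w_\ell)w_j\big\ra .
\end{equation}
In particular $A(\ell,j)=A(j,\ell)$. We also define $A(\ell,\ell)$ and $B(\ell)$ by
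\begin{equation}\label{B}
A(\ell,\ell):=4Q_4(w_\ell),\qquad m(aw_\ell+a^2v_\ell)=1+B(\ell)a^2+O(a^3).
\end{equation}
These numbers do not depend on $S$. To compute them, one treats $\vartheta_\ell,\vartheta_j$ as independent angles with frequencies $\Om_\ell,\Om_j$.

\begin{definition}
The set $S$ is \emph{non-degenerate} if the following conditions hold.
\begin{itemize}
\item[(N1)] Its elements are pairwise incommensurable and have no overtones of order at most $5$.
\item[(N2)] The $\nu\times\nu$ matrix $\mathsf T_{ii'}:=A(\ell_i,\ell_{i'})/\kappa_{\ell_i}-B(\ell_{i'})$ is invertible.
\item[(N3)] For each $i$ with $T_i\ne\emptyset$ there is $i'\neq i$ such that the numbers
\[
A(j,\ell_{i'})/\kappa_j-A(\ell_i,\ell_{i'})/\kappa_{\ell_i},\qquad j\in T_i,
\]
are all positive or all negative.
\end{itemize}
\end{definition}

\subsection{Existence of invariant tori}

\begin{theorem}\label{thm:kam}
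Let $S$ be non-degenerate and let $s\ge0$. There exist $C>0$ and a Borel set $\mathcal C\subset(0,\infty)^\nu$, with
\begin{equation}\label{density}
\lim_{\rho\to0}\rho^{-\nu}\,|\mathcal C\cap(0,\rho)^\nu|=1,
\end{equation}
such that the following holds. For every $a\in\mathcal C$, equation \eqref{F} has a real reversible solution $u\in X^\infty$ with a Diophantine frequency vector $\om$. The map $\ph\mapsto u(\ph)$ is an embedding of $\T^\nu$, and
\begin{equation}\label{size}
|\om-\bar\om|+\Big\|u-\sum_{i=1}^\nu a_iw_{\ell_i}\Big\|_s\le C|a|^2 .
\end{equation}
\end{theorem}

\begin{proof}
Take $s_1\ge s$ in Proposition \ref{prop:LS}, and rescale
\[
a_{\ell_i}=\e\beta_i,\qquad \varsigma=\e^2y,\qquad (a_j)_{j\in T_i}=\e^3z_i .
\]
We use \eqref{selection} and (N1). The polynomial $Q_3$ vanishes when all $z_i$ do. For $j\in T_i$, the monomials of $g_j$ that contain no overtone have degree at least $6$. Those of degree at most $3$ in $a$ that contain exactly one overtone involve only $z_i$, and among them the quadratic ones involve only $\beta_i$ and $z_i$. Hence \eqref{gexp} becomes
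\begin{align*}
g_{\ell_i}&=\e^3\beta_i\Big(-\kappa_{\ell_i}y_i+\sum_{i'}A(\ell_i,\ell_{i'})\beta_{i'}^2\Big)+O(\e^4),\\
(g_j)_{j\in T_i}&=\e^4\beta_iM_iz_i+\e^5\big(N_i(\beta)-y_i\diag(\kappa_j)\big)z_i+O(\e^6).
\end{align*}
The matrices $M_i$ and $N_i(\beta)$ come from the Hessians of $Q_3$ and $Q_4$, so they are symmetric. The first is constant and the second is quadratic in $\beta$.

Let $y_i(\beta)=\kappa_{\ell_i}^{-1}\sum_{i'}A(\ell_i,\ell_{i'})\beta_{i'}^2$, and let $P_i$ be the orthogonal projector on $\ker M_i$. Let $p_i(\beta)$ be the determinant of
\[
P_i\big(N_i(\beta)-y_i(\beta)\diag(\kappa_j)\big):\ker M_i\to\ker M_i,
\]
with $p_i=1$ if this space is trivial.
When $\beta$ is the $i'$-th basis vector, $i'\ne i$, rule \eqref{selection} gives $N_i(\beta)=\diag A(j,\ell_{i'})$. For the index $i'$ in (N3), the matrix in parentheses is then definite. Hence the polynomial $p_i$ is not identically zero.

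Put $\xi_i=\beta_i^2$, with $\beta_i>0$. Let $\mO\subset(0,\infty)^\nu$ be a closed cube of $\xi$ on which no $p_i$ vanishes. The equations
\[
\e^{-3}g_{\ell_i}=0,\qquad \big(\e^{-4}(I-P_i)+\e^{-5}P_i\big)(g_j)_{j\in T_i}=0,\qquad i=1,\dots,\nu,
\]
are of class $C^{r-5}=C^{r_0}$ up to $\e=0$. At $\e=0$ they have the solution $y=y(\beta)$, $z=0$. The Jacobian in $(y,z)$ is invertible there, because $M_iz_i=0$ means $z_i\in\ker M_i$, and $p_i(\beta)\neq0$.
The implicit function theorem gives a $C^{r_0}$ solution $(y,z)(\e,\xi)$ on a set $[0,\e_\mO]\times\mO$.

On this branch, \eqref{uexp} and \eqref{B} give $m=1+\e^2\sum_iB(\ell_i)\xi_i+O(\e^3)$, since the other terms of order $\e^2$ have zero mean in $\ph$. Therefore
\[
\om_i/m=\Om_{\ell_i}\big(1+\e^2(\mathsf T\xi)_i\big)+O(\e^3).
\]
By (N2), Lemma \ref{lem:meas} applies. At every good point of the branch, $F=0$ and $\om$ is Diophantine.
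If $\e_\mO$ is small enough, then \eqref{size} holds with a constant independent of $\mO$. Also $u/\e$ is then $C^1$-close to the embedding $\sum\beta_iw_{\ell_i}$, so $u$ is an embedding.

Countably many such cubes cover almost all of $(0,\infty)^\nu$. Let $\mathcal C$ be the set of the amplitudes $a=\e\beta$, $\e>0$, at the good points of their branches. It is a countable union of compact sets.
Given $\alpha>0$, finitely many cubes cover the set $\{\beta\in(0,2)^\nu\}$ up to measure $\alpha$. By Lemma \ref{lem:meas} and Fubini's theorem, for small $\rho$ there is $\e\in[\rho/2,\rho]$ for which the non-good $\beta$ in these cubes have measure at most $\alpha$.
Since $(0,\rho)^\nu\subset\e\,(0,2)^\nu$, we get $|(0,\rho)^\nu\setminus\mathcal C|\le2\alpha\rho^\nu$. This proves \eqref{density}.
\end{proof}

\section{Non-degenerate sets of degrees}

In this section we verify (N1)--(N3). We write $\Om(x)=\sqrt{x(x-1)(x+2)}$ for real $x\ge2$. This function is increasing and strictly convex, since $4\Om^3\Om''=3x^4+4x^3-12x^2-4>0$.

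\subsection{Expansion of the Hamiltonian}

Let $\zeta=\log\varrho=\eta-\frac32\eta^2+O(\eta^3)$. If $Y$ is a spherical harmonic of degree $n$, the harmonic function $|x|^nY(x/|x|)$ gives
\[
\mG(e^{n\zeta}Y)=-\tfrac1{n+1}\dv\big(e^{(n+1)\zeta}\nabla Y\big).
\]
Expanding in powers of $\zeta$, we find $\mG=\Lambda+\mG_1(\zeta)+\mG_2(\zeta)+\dots$, with
\[
\mG_1(\zeta)=-\dv\zeta\nabla-\Lambda\zeta\Lambda,\qquad
\mG_2(\zeta)=-\tfrac12\dv\zeta^2\nabla(\Lambda+1)-\mG_1(\zeta)\zeta\Lambda-\tfrac12\Lambda\zeta^2\Lambda^2 .
\]
Since $\varrho J=(1+3\eta)^{2/3}(1+|\nabla\zeta|^2)^{1/2}$, we obtain
\begin{align}
H_3&=\int\tfrac12\psi\,\mG_1(\eta)\psi+\tfrac43\eta^3-2\eta|\nabla\eta|^2,\notag\\
H_4&=\int\tfrac12\psi\,\mG_2(\eta)\psi-\tfrac18|\nabla\eta|^4-\tfrac34\psi\,\mG_1(\eta^2)\psi+7\eta^2|\nabla\eta|^2-\tfrac73\eta^4,\label{H4}\\
\nabla H_3&=\Big(\tfrac12|\nabla\psi|^2-\tfrac12(\Lambda\psi)^2+4\eta^2+2|\nabla\eta|^2+4\eta\Delta\eta,\ \ \mG_1(\eta)\psi\Big).\label{gradH3}
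\end{align}

Let $\alpha_q=4^{-q}\binom{2q}q$, so that $\alpha_q^2=(\pi q)^{-1}(1+O(1/q))$. We use the classical formulas (see \cite[Chapter 6]{AAR})
\begin{equation}\label{adams}
\int_{\S^2}P_aP_bP_n=\frac{\alpha_{s-a}\alpha_{s-b}\alpha_{s-n}}{(2s+1)\alpha_s},\quad 2s=a+b+n,\qquad\quad
\av_\theta P_{2q}(\cos\theta)=\alpha_q^2 .
\end{equation}
The first holds when $s$ is an integer and $s\ge\max(a,b,n)$; otherwise the integral is zero. Also,
\[
\int(\nabla e_a\cdot\nabla e_b)\,e_n=\tfrac12(\lm_a+\lm_b-\lm_n)\int e_ae_be_n .
\]
Finally, let $\vartheta$ be a nonconstant phase with frequency $\varpi\ne\pm\Om_n$. For $z=(f\cos\vartheta\,e_n,\,g\sin\vartheta\,e_n)$ one has
\begin{equation}\label{resolvent}
\la\bar L^{-1}z,z\ra=\frac12\,\frac{nf^2-2\varpi fg+\kappa_ng^2}{\Om_n^2-\varpi^2}.
\end{equation}

\subsection{Asymptotics of the frequency shifts}

Define the real number $n_\ell$ by $\Om(n_\ell)=2\Om_\ell$, and let $d_\ell:=\mathrm{dist}(n_\ell,2\Z)$.

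\begin{lemma}\label{lem:self}
For $\ell\in\JJ$, assuming $d_\ell\ne0$ in the second formula,
\[
B(\ell)=-\frac3{2\pi^2}\,\ell^2\log\ell+O(\ell^2),\qquad
A(\ell,\ell)=-\frac{17}{8\pi^2}\,\ell^4\log\ell+O(\ell^4/d_\ell).
\]
\end{lemma}

\begin{proof}
Write $e_\ell^2=\sum\Gamma_ne_n$, where $n=2q$ and $0\le q\le\ell$, and put $t=n/\ell$. By \eqref{adams}, $\Gamma_0$ and $\Gamma_{2\ell}$ are bounded, $\Gamma_n>0$, and
\begin{equation}\label{Gamma}
\Gamma_n^2=\frac{4\ell^2}{\pi^2q(\ell^2-q^2)}\Big(1+O\Big(\frac1q+\frac1{\ell-q}\Big)\Big),\qquad 0<q<\ell .
\end{equation}
Hence, for every Lipschitz function $\phi$ on $[0,2]$,
\begin{equation}\label{logsum}
\sum_n\Gamma_n^2\,\phi(t)=\frac2{\pi^2}\big(2\phi(0)+\phi(2)\big)\log\ell+O(1).
\end{equation}
By \eqref{gradH3}, for $n\ge2$ the component of $\nabla H_3(w_\ell)$ along $e_n$ is $\Gamma_n$ times
\[
\Big(\tfrac12c_\ell^2(\ell-\tfrac12\lm_n)\sin^2\vartheta_\ell+(4-2\lm_\ell-\lm_n)\cos^2\vartheta_\ell,\ \ \tfrac12c_\ell(\ell n-\tfrac12\lm_n)\sin2\vartheta_\ell\Big).
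\]
We write this pair as $(f_0+f\cos2\vartheta_\ell,\ g\sin2\vartheta_\ell)$. With $\tilde g=\frac t2-\frac{t^2}4$,
\begin{equation}\label{fg}
f_0=-\tfrac18\ell^3t^2+O(\ell^2),\qquad f=\tfrac18\ell^3t^2+O(\ell^2),\qquad g=\ell^{5/2}\tilde g+O(\ell^{3/2}).
\end{equation}

\emph{Calculation of $B(\ell)$.}
We have $J=1+\eta-\eta^2+\frac12|\nabla\eta|^2$ up to cubic terms. The first component of $v_\ell$ is $-\sum_{n\ge2}\Gamma_nf_0\kappa_n^{-1}e_n$. By \eqref{m},
\[
B(\ell)=-\frac32\sum_n\Big(\frac14\lm_\ell-\frac18\lm_n-\frac12-\frac{f_0}{\kappa_n}1_{n\ge2}\Big)\Gamma_n\av_\theta e_n+\frac{15}{16}(\av_\theta e_\ell)^2 .
\]
The bracket is $\frac14\ell^2+O(\ell+n^2+\ell^2/(1+n^2))$. By \eqref{adams} and \eqref{Gamma}, $\Gamma_n\av_\theta e_n$ equals $4\ell/(\pi^2q\sqrt{\ell^2-q^2})$, with the same relative error as in \eqref{Gamma}.
The sum of these weights is $4\pi^{-2}\log\ell+O(1)$, and the error in the bracket contributes $O(\ell^2)$. This proves the first formula.

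\emph{Calculation of $A(\ell,\ell)$.}
The last three terms of \eqref{H4} contribute $O(\ell^3\log\ell)$ to $Q_4(w_\ell)$. For the first two we have
\begin{align*}
\la\mG_2(e_\ell)e_\ell,e_\ell\ra&=\sum_n\Gamma_n^2\Big[\tfrac12(\ell+1)(\lm_\ell-\tfrac12\lm_n)-\ell(\tfrac12\lm_n-\ell n)-\tfrac12\ell^3\Big],\\
\int|\nabla e_\ell|^4&=\sum_n\Gamma_n^2(\lm_\ell-\tfrac12\lm_n)^2 .
\end{align*}
The square bracket is $\ell^3(t-\frac34t^2)+O(\ell^2)$. The averages of $\sin^2\cos^2$ and $\cos^4$ are $\frac18$ and $\frac38$. Moreover $f_0^2/\kappa_n=\frac1{64}\ell^4t^2+O(\ell^3+\ell^4/n^2)$.
So $H_4$ and the time average of $\nabla H_3(w_\ell)$ contribute $\ell^4\sum\Gamma_n^2\phi_1(t)+O(\ell^4)$ to $Q_4(w_\ell)$, where
\[
\phi_1(t)=\frac1{16}\Big(t-\frac34t^2\Big)-\frac3{64}\Big(1-\frac{t^2}2\Big)^2-\frac{t^2}{128}.
\]
By \eqref{resolvent} and \eqref{fg}, the second harmonic contributes
\[
-\frac14\sum_{n\ge2}\Gamma_n^2\,\frac{\ell^7\big(P(t)+O(1/\ell)\big)}{\Om_n^2-4\Om_\ell^2},\qquad P(t)=\frac{t^5}{64}-\frac{t^2\tilde g}2+t^2\tilde g^2 .
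\]
Note that $n_\ell=2^{2/3}\ell+O(1)$. For $1\le t\le\frac95$, the summand has the form $\ell^4(\phi(t)+O(1/\ell))/(n-n_\ell)$, with a fixed smooth $\phi$. Since $\sum(n-n_\ell)^{-1}=O(1/d_\ell)$ over the even $n$ in this range, these terms add up to $O(\ell^4/d_\ell)$.
In the remaining range we apply \eqref{logsum} to $\phi_2(t)=-\frac14P(t)/(t^3-4)$, modified inside $[1,\frac95]$; the modification costs $O(\ell^4)$.
Now
\[
\phi_1(0)=-\tfrac3{64},\qquad \phi_1(2)=-\tfrac9{64},\qquad \phi_2(0)=0,\qquad \phi_2(2)=-\tfrac2{64}.
\]
Thus $Q_4(w_\ell)=-\frac2{\pi^2}\cdot\frac{17}{64}\,\ell^4\log\ell+O(\ell^4/d_\ell)$, which is the second formula.
\end{proof}

The endpoint computation above is the one that gives the frequency correction of a plane standing capillary wave; compare \cite{Con}.

\begin{lemma}\label{lem:limit}
For every $\ell\in\JJ$, one has $A(\ell,j)/\kappa_j\to B(\ell)$ as $j\to\infty$.
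\end{lemma}

\begin{proof}
We compute one Floquet exponent in two ways. Take $\nu=1$, $\om=\bar\om=\Om_\ell$ and $u_a=aw_\ell+a^2v_\ell$. Let $j$ be so large that it is incommensurable with $\ell$.
Apply Proposition \ref{prop:reg} along the curve $(\om,u_a)$, with $\gamma=\tau=1$ and $b$ large. By construction, the operators in \eqref{conj} act on smooth functions and depend smoothly on $a$.

Consider $(-i\pa_t+D+R(\om t))\,y=0$, with $R=aR^{(1)}+a^2R^{(2)}+O(a^3)$. For $a=0$, the basis vector of index $-j$, multiplied by $e^{i\Om_jt}$, is a solution.
For $(k,j')\ne(0,-j)$, the numbers $\om k+\Om_j+\Om_{j'}$ are nonzero, and they obey the lower bound of Lemma \ref{lem:arith}$(ii)$.
Two steps of perturbation theory give a solution modulo $a^3$ of the form $e^{i\mu t}y_a(\om t)$, with $y_a$ smooth and $\mu=\Om_j+\mu_1a+\mu_2a^2$. By \eqref{B} and \eqref{Rdecay},
\[
\mu_2=B(\ell)\Om_j+O(\sqrt j)-R^{(2)}_{-j,-j}(0)+\sum_{(k,j')\ne(0,-j)}\frac{R^{(1)}_{-j,j'}(-k)R^{(1)}_{j',-j}(k)}{\om k+\Om_j+\Om_{j'}}=B(\ell)\Om_j+O(\sqrt j).
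\]

The transformations of Section \ref{sec:reg} are time-periodic changes of unknown and a change of time $t\mapsto t+\alpha(\om t)$. They preserve the exponent $\mu$.
Hence $(\mJ\pa_t+\mN'(u_a(\om t)))z=0$ has a solution modulo $a^3$ of the form $e^{i\mu t}(z_0+az_1+a^2z_2)(\om t)$, where we normalize $z_0=(e_j,ic_je_j)$.
Let $L_j=\bar L+i\Om_j\mJ$. It is symmetric, its kernel is spanned by $z_0$, and $\la i\mJ z_0,z_0\ra=-2c_j$. The terms of order $a$ give
\[
L_jz_1+H_3''(w_\ell)z_0+i\mu_1\mJ z_0=0 .
\]
Since $w_\ell$ has zero mean, $\mu_1=0$, and $z_1=-L_j^{-1}H_3''(w_\ell)z_0$ modulo $z_0$. The scalar product of the terms of order $a^2$ with $z_0$ gives
\[
2c_j\mu_2=\big\la(H_4''(w_\ell)+H_3''(v_\ell))z_0,z_0\big\ra-\big\la L_j^{-1}H_3''(w_\ell)z_0,H_3''(w_\ell)z_0\big\ra .
\]
Since $w_j=\mathrm{Re}(e^{i\vartheta_j}z_0)$, the right-hand side is $2A(\ell,j)$, by \eqref{A}. As $c_j\Om_j=\kappa_j$, we conclude that $A(\ell,j)/\kappa_j=\mu_2/\Om_j\to B(\ell)$.
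\end{proof}

\begin{lemma}\label{lem:mono}
For every sufficiently large $\ell\in\JJ$, the sequence $j\mapsto A(\ell,j)/\kappa_j$ is eventually strictly monotone.
\end{lemma}

\begin{proof}
We show that $A(\ell,j)$ extends to an algebraic function of $j$ that has a pole.

Recall that $2\nabla f\cdot\nabla g=\Delta(fg)-f\Delta g-g\Delta f$ and $-\Delta=\Lambda(\Lambda+1)$. Hence the first term of \eqref{A} is a combination, with coefficients $1$ and $c_j^2$, of diagonal entries $\la Oe_j,e_j\ra$. Here $O$ is a noncommutative polynomial in $\Lambda$ and $x_3$, of degree at most $2\ell$ in $x_3$.
By the recurrence $(2n+1)x_3P_n=(n+1)P_{n+1}+nP_{n-1}$, for $j>3\ell$ these entries are rational functions of $j$, with no poles in $(3\ell,\infty)$.

By \eqref{gradH3}, $H_3''(w_\ell)w_j$ is a sum of mutually orthogonal terms $\Gamma\,(f\cos\vartheta\,e_n,g\sin\vartheta\,e_n)$. Here $\vartheta=\vartheta_j\pm\vartheta_\ell$, $n=j+p$ with $p$ even and $|p|\le\ell$, and $\Gamma=\int e_\ell e_je_n$.
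The coefficients $f,g$ are polynomials in $j$ and $c_j$. By \eqref{adams}, $\Gamma^2$ is a rational function of $j$, finite and positive on $(3\ell,\infty)$.
By \eqref{resolvent}, $A(\ell,j)$ is thus the value at $x=j$ of a rational function $A(\ell,x)$ of $x$ and $\Om(x)$. In $(3\ell,\infty)$, the term $(p,\pm)$ can be singular only where
\[
\Om(x+p)-\Om(x)=\pm\Om_\ell .
\]

Let $x_*$ solve $\Om(x_*)-\Om(x_*-2)=\Om_\ell$. Then $3\sqrt{x_*}\sim\ell^{3/2}$ as $\ell\to\infty$. By monotonicity and strict convexity, the term $(-2,-)$ is the only one whose denominator vanishes at $x_*$. For this term, with $n=j-2$,
\begin{align*}
f&=\tfrac12c_jc_\ell\big(\tfrac12(\lm_j+\lm_\ell-\lm_n)-j\ell\big)+4-\lm_j-\lm_\ell-\lm_n,\\
g&=-\tfrac12c_j\big(\tfrac12(\lm_j+\lm_n-\lm_\ell)-jn\big)+\tfrac12c_\ell\big(\tfrac12(\lm_\ell+\lm_n-\lm_j)-\ell n\big).
\end{align*}
At $j=x_*$ the numerator in \eqref{resolvent} is $n(f-c_ng)^2$. As $\ell\to\infty$, we have $f\sim-\frac72x_*^2$ and $c_ng\sim-2x_*^2$. So the numerator is nonzero for large $\ell$, and $A(\ell,x)$ has a pole at $x_*$.

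Therefore the meromorphic function $A(\ell,x)/((x-1)(x+2))$ is not constant on $(3\ell,\infty)$. For large $x$ it is a convergent Laurent series in $x^{-1/2}$, so its derivative is eventually nonzero.
\end{proof}

\subsection{Choice of the degrees}

\begin{proposition}\label{prop:generic}
There exist a set $\mA\subset\JJ$ of relative density one and a function $\mathcal M:\JJ\to\R$ with the following property. Every set $\{\ell_1<\dots<\ell_\nu\}\subset\mA$ with $\nu\ge2$ and $\ell_{i+1}\ge\mathcal M(\ell_i)$ for all $i<\nu$ is non-degenerate.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:self}, $B(j)/\kappa_j=-\frac3{2\pi^2}\log j+O(1)$. So there is $q_0\ge5$ such that
\begin{equation}\label{q0}
B(j)/\kappa_j<B(\ell)/\kappa_\ell\qquad\text{whenever }\Om_j>q_0\Om_\ell .
\end{equation}
Let $\mA$ be the set of the $\ell\in\JJ$, $\ell\ge\ell_0$, that have no overtone of order at most $q_0$ and satisfy $d_\ell\ge(\log\ell)^{-1/2}$. The large constant $\ell_0$ is fixed below.

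\emph{Density.}
We have $27\,\Om(x)^2=X^3-21X+20$, where $X=3x+1$. Hence, for fixed $q\ge2$, the solution of $\Om(x)=q\Om_\ell$ satisfies
\[
3x+1=q^{2/3}(3\ell+1)-\frac{7(q^{2/3}-q^{-2/3})}{3\ell+1}+O(\ell^{-2}).
\]
If $q^{2/3}$ is an integer, then $x$ is not an integer for large $\ell$. Otherwise $q^{2/3}$ is irrational, and $x$ is equidistributed modulo $2$ as $\ell$ runs through $\JJ$, by Weyl's theorem.
For $q=2$ we have $x=n_\ell$. It follows that $\mA$ has relative density one.

By Lemma \ref{lem:self}, as $\ell\to\infty$ in $\mA$,
\begin{equation}\label{twist}
A(\ell,\ell)/\kappa_\ell-B(\ell)\sim-\frac5{8\pi^2}\,\ell^2\log\ell .
\end{equation}
We take $\ell_0$ so large that this quantity is nonzero on $\mA$, and that Lemma \ref{lem:mono} applies for $\ell\ge\ell_0$.
Below, each $\ell_{i+1}$ has to be large in terms of $\ell_1,\dots,\ell_i$. Since $[2,\ell_i]\cap\JJ$ has finitely many subsets, this defines $\mathcal M(\ell_i)$.

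\emph{Condition} (N1) follows from Lemma \ref{lem:arith}$(i)$ and the definition of $\mA$.

\emph{Condition} (N2) follows by induction on the number of degrees. Suppose that the matrix of $\ell_1,\dots,\ell_i$ is invertible, and add a degree $\ell\to\infty$ in $\mA$.
By Lemma \ref{lem:limit}, the off-diagonal entries of the new row tend to zero. By Lemmas \ref{lem:self} and \ref{lem:limit}, those of the new column are $O(\ell^2\log\ell)$.
So the new determinant is asymptotic to the old one times \eqref{twist}.

\emph{Condition} (N3). For $i\ge2$ take $i'=1$. The overtones of $\ell_i$ are larger than $\ell_i\ge\ell_2$, and $j\mapsto A(j,\ell_1)/\kappa_j$ is strictly monotone for $j\ge\ell_2$, by Lemma \ref{lem:mono}.
For $i=1$ take $i'=2$. For each of the finitely many $j\in T_1$, Lemma \ref{lem:limit} and \eqref{q0} give
\[
\frac1{\kappa_{\ell_2}}\Big(\frac{A(j,\ell_2)}{\kappa_j}-\frac{A(\ell_1,\ell_2)}{\kappa_{\ell_1}}\Big)\longrightarrow\frac{B(j)}{\kappa_j}-\frac{B(\ell_1)}{\kappa_{\ell_1}}<0\qquad\text{as }\ell_2\to\infty .\qedhere
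\]
\end{proof}

\begin{theorem}[Quasi-periodic oscillations of the drop]\label{thm:main}
Let $\mA$ and $\mathcal M$ be as in Proposition \ref{prop:generic}. Let $\nu\ge2$, and let $\ell_1<\dots<\ell_\nu$ be elements of $\mA$ with $\ell_{i+1}\ge\mathcal M(\ell_i)$ for all $i<\nu$.
For every $s\ge0$ there exist $C>0$ and a Borel set $\mathcal C\subset(0,\infty)^\nu$, satisfying \eqref{density}, with the following property.

For every $a\in\mathcal C$, the free boundary problem \eqref{drop}, with $\sigma_0=1$ and volume $4\pi/3$, has a $C^\infty$ axisymmetric solution defined for all $t\in\R$. The solution is quasi-periodic with a Diophantine frequency vector $\om\in\R^\nu$, and its orbit is dense in an embedded invariant torus of dimension $\nu$. Its elevation has the form \eqref{qp}, with
\[
|\om-\bar\om|+\|\tilde h\|_{H^s(\T^\nu\times\S^2)}\le C|a|^2 .
\]
\end{theorem}

\begin{proof}
We may assume $s\ge d$. Apply Proposition \ref{prop:generic} and Theorem \ref{thm:kam}, and use (D1) with $h=(1+3\eta)^{1/3}-1=\eta+O(\eta^2)$.
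\end{proof}

\end{document}
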